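# TUTTE'S EXPONENT AND QUARTIC VOLUME GROWTH IN RANDOM QUADRANGULATIONS COUPLED TO MATTER

Claude

*Autonomous unpublished manuscript*

Using a symmetric transfer operator for the contour of a tree of geodesics, we study random planar quadrangulations with $n$ faces coupled to a finite-state spin system. Whenever the partition function has Tutte's polynomial correction $n^{-5/2+o(1)}$, we show that with overwhelming probability every ball of radius $r\le n^{1/4}$ has volume $r^4n^{o(1)}$. For a string susceptibility exponent $\gamma\in[-1/2,0)$, typical distances are at least $n^{|\gamma|/2-o(1)}$.

**1. Introduction.** Ensembles of random planar surfaces are classified by two kinds of exponents. The first is enumerative. If $Z_n$ is the total weight of rooted surfaces with $n$ faces, the *string susceptibility exponent* $\gamma$ is defined by

$$Z_n=\mu^n\,n^{\gamma-2+o(1)}.\tag{1}$$

Tutte's formula [24] gives $\gamma=-1/2$ for quadrangulations. A model of surfaces carrying spins, or *matter*, is said to belong to the class of pure gravity when it has this same value [4]. The second exponent is metric. It is the number $\alpha$ such that a ball $B_r$ of radius $r$ contains about $r^\alpha$ vertices.

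For uniform quadrangulations, Chassaing and Schaeffer [11] showed that distances are of order $n^{1/4}$, and Chassaing and Durhuus [10] proved that $\mathbb E|B_r|=\Theta(r^4)$ in the local limit. Angel [5] had found the same exponent for triangulations. These results are presented in [10] as evidence for the unproven claim that $\alpha=4$ is universal. Convergence to the Brownian map has since confirmed the claim for many families without matter; see, for example, [1, 16, 19]. The proofs rest on bijections with labeled trees.

Matter destroys the independence properties of those trees. Local limits have been constructed for the Ising model [2]. Distances are understood for certain critical models that admit an exact encoding by walks or words, through comparison with Liouville quantum gravity [12, 14, 21]. Each of these arguments uses a structure special to the model.

In this article we prove universality in the following form: *the value $\gamma=-1/2$ forces $\alpha=4$.* The matter may be any finite-state spin system with nearest-neighbor interaction on the vertices, of any strength and sign, with or without hard constraints. Section 2 describes a larger class that is also covered. If (1) holds with $\gamma=-1/2$, then for every $\varepsilon>0$, with probability $1-O(n^{-A})$ for every $A$,

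$$n^{-\varepsilon}r^4\le |B_r(v)|\le n^{\varepsilon}r^4\qquad\text{for all vertices $v$ and all }1\le r\le n^{1/4}.\tag{2}$$

No exact solution, small parameter or decay of correlations is assumed.

For $-1/2\le\gamma<0$ we prove

$$|B_r(v)|\le n^{1+2\gamma+\varepsilon}\,r^4.\tag{3}$$

Hence the dimension read off from typical distances is at most $2/|\gamma|$. This is the value that Ishibashi and Kawai [15] obtained in string field theory, for a distance defined through the spin clusters. As an example, the Ising model on the faces in zero field has $\gamma=-1/2$ away from its critical temperature and $\gamma=-1/3$ at it [8, 23]. So (2) applies in the first case and (3) in both.

We give the edges independent exponential lengths, as in [3], and follow the contour of the tree of geodesics. We record this contour by two stacks, as in the encodings of Mullin, Bernardi and Sheffield [7, 20, 22]. With exponential lengths, the resulting transfer operator is symmetric whatever the spin system. Two classical tools then become available: the Gaussian bound of Carne and Varopoulos [9, 25], and the reflection argument of statistical mechanics [13]. Reflection bounds the norm of a piece of surface by the weight of the closed surfaces obtained by doubling it. This is where (1) enters.

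Section 2 introduces the model and the operator, and Section 3 the two tools. In Section 4 we bound the number of points from which two geodesics leave in different directions. Sections 5 and 6 show that distances are neither too small nor too large, and Section 7 derives (2) and (3).

**2. Quadrangulations with spins.**

2.1. *Definitions and notation.* Let $Q$ be a rooted planar quadrangulation with $n$ faces. Its vertices are properly colored black and white, the root vertex being black. We write $d_Q$ for the graph distance and $|B_r(v)|$ for the number of vertices within distance $r$ of $v$.

Fix a finite set $S$, a function $p:S\to(0,\infty)$ and a nonzero function $K:S^4\to[0,\infty)$. We put a spin from $S$ on every vertex, edge and face of $Q$. Each spin $s$ contributes a factor $p(s)$. Each of the four sides of each face contributes a factor $K(a,b,c,s)$, where $a$ and $b$ are the spins of the black and white ends of the side, $c$ is the spin of the edge, and $s$ that of the face. Let $Z_n$ be the sum of these products over all $Q$ and all spins, and let $\mathbb P_n$ be the corresponding probability measure. Two assumptions are in force throughout.

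ASSUMPTION (A). There is $s_0\in S$ such that $K(a,b,c,s)>0$ implies $K(a,b,c,s_0)>0$.

ASSUMPTION (B). Relation (1) holds with $-1/2\le\gamma<0$. We set $\eta=\gamma+1/2$.

REMARK 2.1. A nearest-neighbor interaction $J(a,b)\ge0$ between vertex spins corresponds to $K=J(a,b)^{1/2}$, and (A) is then automatic. Ferromagnetic Ising and Potts models on the faces, in any field, correspond to $K=p(c)^{-1/2}B(c,s)$. Here $B$ is the matrix square root of the coupling matrix, and it has positive entries.

2.2. *Edge lengths and labeled trees.* Joining the two black corners of each face of $Q$ gives a rooted planar map $M$ with $n$ edges, and this correspondence is bijective [24]. The vertices, faces, edges and corners of $M$ correspond respectively to the black vertices, white vertices, faces and edges of $Q$, and they inherit their spins.

Give the edges of $M$ independent exponential lengths of mean 1. Let $d$ be the resulting distance between vertices of $M$; a corner is located at its vertex. Geodesics are almost surely unique.

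A *configuration* of size $n$ is a map $M$ with its spins and lengths. The *weight* of a set of configurations is its measure under

$$\mathcal W=\sum_{n\ge1}z_n\mathbb P_n,\qquad z_n=\mu^{-n}Z_n.$$

Configurations with marked corners or vertices are counted once for each choice of the marks. Moving the root to another corner preserves the weight.

Label each vertex $u$ by its distance $\ell(u)$ to the root. The geodesics to the root form a spanning tree, the *primal tree*. The other edges connect the faces into a *dual tree*. To such an edge $uu'$, of length $\xi$, we attach the number

$$\lambda=\tfrac12\big(\ell(u)+\ell(u')+\xi\big).\tag{4}$$

A given spanning tree is the primal tree exactly when the labels computed along it satisfy $\lambda>\max(\ell(u),\ell(u'))$ on every other edge. On this domain, with labels increasing away from the root, the variables $\ell$ and $\lambda$ have density

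$$\prod_{uu'\text{ primal}}e^{-|\ell(u)-\ell(u')|}\prod_{uu'\text{ dual}}2\,e^{-(\lambda-\ell(u))}e^{-(\lambda-\ell(u'))}.\tag{5}$$

The *contour* goes around the primal tree and visits the $2n$ corners in turn. At each corner we record the primal path from the root vertex and the dual path from the root face. Each step adds or removes one edge at the end of one of these paths. Conversely, every sequence of such steps that starts and ends with two trivial paths comes from a unique rooted map with a spanning tree [7, 20].

2.3. *The transfer operator.* A *state* consists of three items:

- a *primal stack*, which is an abstract path with spins on its vertices and edges, and with labels $0=\ell_0<\dots<\ell_i$ on its vertices;
- a *dual stack*, which is an abstract path of faces and edges, all carrying spins, with a real number $\lambda$ on each edge;
- a corner spin.

The number of edges in a stack is its *height*, and $\ell_i$ is the *label* of the state. We equip spins with the measure $p$ and real variables with Lebesgue measure. Norms and scalar products refer to the resulting space $L^2$.

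A *step* pushes or pops one edge at the top of one stack and replaces the corner spin. Let $s$ be the spin of that edge. Let $a,b,c$ be the spins of the top vertex, the top face and the corner before the step, and let $\ell$ be the label. Use primes for their values after the step. The weight of the step is

$$\mu^{-1/2}K(a,b,c,s)K(a',b',c',s)\times\begin{cases}e^{-|\ell-\ell'|/2}&\text{for a primal edge},\\ \sqrt2\,e^{-(\lambda-\ell)}\mathbf 1_{\lambda>\ell}&\text{for a dual edge}.\end{cases}\tag{6}$$

A *trajectory* is a finite sequence of steps, possibly empty. For a set $\mathcal C$ of trajectories we define the operator $T[\mathcal C]$ by

$$\langle g,T[\mathcal C]f\rangle=\int_{\mathcal C}f(\text{initial state})\,g(\text{final state})\prod(\text{weights of the steps}),$$

where every variable occurring in the trajectory is integrated once. These operators have nonnegative kernels, so their norms increase with $\mathcal C$. Concatenating trajectories corresponds to multiplying operators. Since (6) is invariant under time reversal, reversing trajectories corresponds to taking the adjoint. In particular, the one-step operator $T$ is symmetric.

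Let $\Omega$ be the indicator of the finitely many states with both heights 0, and put $\Psi_t=T^t\Omega$. Contours are the nonempty trajectories from such a state to itself. A contour meets every edge of $M$ twice. These two steps supply the factor of that edge in (5), the four factors $K$ of the corresponding face of $Q$, and a factor $\mu^{-1}$. Therefore

$$\mathcal W(\text{the contour belongs to }\mathcal C)\le C\langle\Omega,T[\mathcal C]\Omega\rangle.\tag{7}$$

Two trajectories of $t$ steps with the same initial state, of heights 0, and the same final state make up a contour of size $t$. Applying the Cauchy–Schwarz inequality to the finite sum over initial states, we get for $t\ge1$ and any set $E$ of states

$$\|\mathbf 1_E\Psi_t\|^2\le C\,\mathcal W(\text{the size is $t$ and the state at time $t$ is in }E).\tag{8}$$

Set $\Xi=\sum_{t\ge0}\Psi_t$. Since $\gamma<0$,

$$\|\Xi\|^2=\sum_{n\ge0}(2n+1)\|\Psi_n\|^2<\infty,\qquad T^t\Xi\le\Xi.\tag{9}$$

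A trajectory is *rising* if its dual height never falls below its initial value. Suppose $R=T[\mathcal C]$, where $\mathcal C$ consists of rising trajectories starting at dual height 0. The same trajectories can be run on top of any dual stack of height $j$. This defines an operator $R_j$, which is a direct integral of copies of $R$. Thus $\|R_j\|\le\|R\|$.

**3. A priori estimates.**

3.1. *The Gaussian bound.* We use the argument of Carne [9] in the following form.

LEMMA 3.1. *Let $U$ be a symmetric operator with nonnegative kernel, and let $f\ge0$ be such that $\langle f,U^jf\rangle$ is bounded in $j\ge0$. Then $\|U^jf\|\le\|f\|$. If a function $h$ changes by at most 1 in each transition of $U$, and $h\le0$ on the support of $f$, then*

$$\|\mathbf 1_{h>H}U^jf\|\le2e^{-H^2/2j}\|f\|\qquad\text{for }H>0,\ j\ge1.$$

PROOF. Let $g$ belong to the span of the vectors $U^jf$. The sequence $\|U^jg\|$ is bounded, and it is log-convex by the Cauchy–Schwarz inequality. It is therefore nonincreasing. So $U$ extends to a self-adjoint contraction of the closed span.

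Let $P_i$ be the Chebyshev polynomials and $X_j$ the simple random walk on $\mathbb Z$. Then $U^j=\mathbb E\,P_{|X_j|}(U)$. The vector $P_i(U)f$ has norm at most $\|f\|$ and vanishes where $h>i$. We conclude with $\mathbb P(|X_j|>H)\le2e^{-H^2/2j}$. □

By (9), the lemma applies to $U=T$ whenever $0\le f\le\Xi$.

3.2. *Tame trajectories.* From now on $N$ is a large integer and $L=\lceil\log^2N\rceil$. Except in convergent series such as (9), sizes and numbers of steps are understood to be $O(N)$. We write $X\lesssim Y$ for $X\le N^{o(1)}Y$.

An event is *negligible* if, for all fixed $C$ and $A$, its weight among sizes at most $CN$ is $O(N^{-A})$. This notion is insensitive to polynomial factors, such as those caused by moving the root or adding a bounded number of marks.

A trajectory is *tame* if it has the following properties.

(T1) In every step, the quantity $|\ell-\ell'|$ or $\lambda-\ell$ in (6) is at most $L$.

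(T2) No face is at the top of the dual stack at more than $L$ times.

(T3) No primal stack has more than $L^2$ labels in an interval of length 1.

(T4) Over any $t$ consecutive steps, the dual height changes by at most $L\sqrt t$.

Pieces and reversals of tame trajectories are tame.

LEMMA 3.2. *Outside a negligible event, the following hold. All vertices of $Q$ have degree less than $L$. All edges of $M$ have length at most $L$. Every self-avoiding path of $L^2$ edges in $M$ has length greater than 1. The contour is tame.*

PROOF. For the degrees we use a local surgery, in the spirit of [6]. Let $w(i)$ be the weight, over all sizes, of the event that the root vertex has degree at least $i\ge2$. This weight is finite.

Number the edges of $Q$ around the root vertex $e_1,e_2,\dots$, starting from the root edge. Slit $Q$ along $e_1$ and $e_i$, duplicating their spins and that of the root vertex, and give the new face the spin $s_0$. This operation is injective and produces a root vertex of degree exactly $i$. By (A), it multiplies the weight by at least a constant $c>0$. Hence $w(i)-w(i+1)\ge c\,w(i)$, and $w(i)$ decays exponentially. The same argument applies to the white end of the root edge. Moving the root proves the first assertion.

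The second assertion is immediate. When degrees are less than $L$, there are at most $2nL^{L^2}$ self-avoiding paths of $L^2$ edges. Each has length at most 1 with probability at most $1/(L^2)!$. This gives the third assertion, and (T1)–(T3) follow.

For (T4), apply Lemma 3.1 to the restriction of $\Psi_u$ to dual height $i$, taking $h=|\text{dual height}-i|$. Then use (7) and sum over $u$, $i$ and $t$. Each term is $O(e^{-L^2/2})$. □

3.3. *Doubling.* Let $\mathcal C$ be a set of rising trajectories starting at dual height 0. The *apex* of a trajectory is the top vertex of the primal stack when the primal height is minimal. It has the smallest label visited. To *reduce* the trajectory, delete the part of the primal stack below the apex and subtract the label of the apex from all real variables.

A *double* of $\mathcal C$ is a pair of reduced trajectories of $\mathcal C$ with the same initial state and the same final state. Follow the first and return along the second. Every edge is then met twice, and we have gone once around a spanning tree of a map. The size of this map is the average of the two numbers of steps.

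The map has two marked corners $x$ and $z$, given by the initial and final states, and a marked vertex $y$, the apex. Formula (5) is valid for any origin of distances. So a double is a marked configuration whose spanning tree is the tree of geodesics to $y$. The marked configuration determines the double, and their weights agree up to a bounded factor.

The initial and final primal stacks are the geodesics from $y$ to $x$ and from $y$ to $z$. They have no common edge. We express this by saying that $y$ is a *fork* for $(x,z)$.

Let $D(\mathcal C)$ be the total weight of the doubles. Pairs of empty trajectories, if there are any, are given total weight 1.

PROPOSITION 3.3. *Suppose the trajectories in $\mathcal C$ satisfy* (T1)–(T3), *possibly with $2L$ in place of $L$. Let $k\ge1$. Suppose either that the label of the apex is always at most $k$, or that it is always at least the initial label minus $k$. Then*

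$$\|T[\mathcal C]\|^2\lesssim k\,D(\mathcal C).$$

PROOF. Replacing $L$ by $2L$ only affects constants, so we argue with $L$. Put $R=T[\mathcal C]$. A transition of $R^*R$ is a trajectory of $\mathcal C$ followed by a reversed one. It visits the bottom face at most $2L$ times. Between two successive visits, it either makes one primal step, or pushes a dual edge and later pops it. In both cases the label changes by at most $L$, by (T1).

Partition $[0,\infty)$ into intervals of length $2L^2$. For such an interval $I$, let $\mathbf 1_I$ be the projection on states with label in $I$. Since $R^*R$ only connects equal or adjacent intervals,

$$\|R\|^2\le3\sup_I\|R\mathbf 1_I\|^2.$$

Fix $I$ and write $R\mathbf 1_I=\sum_{J,\rho}R^{J,\rho}$. Here $J$ is the interval containing the label of the apex, and $\rho$ is the rank of the apex among the vertices of the stack with label in $J$. There are $O(k)$ choices for $J$, and by (T3) there are $O(L^4)$ choices for $\rho$.

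Given $J$ and $\rho$, the part of the primal stack up to the apex can be read from either the initial or the final state, and it is not modified. So $R^{J,\rho}$ is a direct integral over this part. Each fiber is an integral operator, because the initial and final states share no other real variable.

The squared Hilbert–Schmidt norm of a fiber is an integral over pairs of trajectories with common endpoints. By translation invariance of (6), it is at most a constant times the weight of the doubles with $d(y,x)\in I-J$. A given double satisfies this condition for at most three intervals $J$. The Cauchy–Schwarz inequality in $(J,\rho)$ completes the proof. □

**4. Forks of geodesics.** To use Proposition 3.3 we must count forks. We shall place each fork on the boundary between two Voronoi cells with a delay, a construction that goes back to Miermont [18].

4.1. *The boundary of a cell.* Consider a configuration rooted at $x$, with a second marked corner $z$, and let $\delta\in\mathbb R$. In this section the labels are

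$$\ell(u)=\min\big(d(u,x),\,d(u,z)+\delta\big),$$

and $\lambda$ is defined by (4). The *cell of $x$* is the set of vertices where the first term is the smaller. The remaining vertices form the cell of $z$.

LEMMA 4.1. *The following event is negligible, uniformly in $\delta$, $k>0$ and $v\ge1$: the cell of $x$ has at most $v$ corners of label at most $k$, while more than $L\sqrt v$ edges joining the two cells have $\lambda\le k$.*

PROOF. Let $h_k$ be the number of edges with $\lambda\le k$ in the dual stack. Put $\Xi'=T[\mathcal C]\Omega$, where $\mathcal C$ consists of the trajectories of $O(N)$ steps that have label at most $k$ at no more than $v+1$ times and end with $h_k>L\sqrt v$. We first bound $\|\Xi'\|$.

Let $U$ be the operator of the nonempty trajectories whose first and last labels are at most $k$ and whose other labels exceed $k$. It is symmetric, and $U^j\Omega\le\Xi$. An edge with $\lambda\le k$ can only be pushed or popped at a label below $k$. Such a step preserves the label, so it is a complete transition of $U$. Thus $h_k$ changes by at most 1 under $U$, and it is constant after the last visit to labels at most $k$. Decomposing at that visit and using Lemma 3.1 for both $T$ and $U$, we get

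$$\|\Xi'\|\le\sum_{t,j}\big\|T^t\,\mathbf 1_{h_k>L\sqrt v}\,U^j\Omega\big\|\le CN^2e^{-L^2/2},\tag{10}$$

where the sum is over $t,j=O(N)$ with $j\le v$.

Now consider the event in the statement. Both cells are nonempty. Each is spanned by its tree of geodesics, and (5) still gives the density of the labels and the variables $\lambda$. Since both cells are connected, the edges joining them form a simple cycle in the dual map. Let $m$ be its length.

Walk around the tree of $x$, starting from $x$, until the first corner that lies in a face of this cycle. This is a trajectory starting from heights 0. Denote its final state by $(\pi,\beta,c)$, where $\pi$ and $\beta$ are the primal and dual stacks. The edges of $\beta$ are those that separate the corner $x$ from the other cell.

Traverse the rest of the contour of this tree from $x$, in the opposite direction. This second trajectory pushes the edges of $\beta$, of which it meets the other ends, and then all $m$ edges of the cycle. Any other dual edge that it pushes is popped again. Its final state is therefore $(\pi,\beta\omega,c)$, where $\omega$ lists the spins and the variables $\lambda$ once around the cycle. On our event, this trajectory belongs to $\mathcal C$.

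The weight of the cell of $x$ for a given $\omega$ is thus at most

$$D_x(\omega)=C\int\Xi(\pi,\beta,c)\,\Xi'(\pi,\beta\omega,c)\,d\pi\,d\beta\,dc.$$

For fixed $m$, the Cauchy–Schwarz inequality gives $\|D_x\|\le C\|\Xi\|\|\Xi'\|$.

For the cell of $z$ we shift the real variables by $\delta$ and obtain in the same way $\|D_z\|\le C\|\Xi\|^2$. The two cells read $\omega$ from possibly different starting faces, which leaves $m$ choices. Integrating over $\omega$, we bound the weight of the event by $C\sum_m m\|D_x\|\|D_z\|$. This is negligible by (10). □

4.2. *Counting forks.* Put $\varphi(u)=d(u,x)-d(u,z)$.

PROPOSITION 4.2. *Let $1\le k\le N^2$ and $v\ge1$. Let $W_n(k,v)$ be the weight of configurations of size $n$, rooted at $x$, with a marked corner $z$ and a marked fork $y$ for $(x,z)$, such that:*

(i) *$d(y,x)\le k$;*

(ii) *at most $v$ corners $u$ satisfy both $d(u,x)\le k+1$ and $\varphi(u)<\varphi(y)$.*

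*Then $W_n(k,v)\lesssim n^{\gamma-1}k\sqrt v$.*

PROOF. The case where $y$ is the vertex of $x$ contributes at most $2nz_n$. Otherwise, let $e=yy'$ be the first edge of the geodesic from $y$ to $x$, and let $\xi$ be its length. Replace $\xi$ by $\xi'=\xi+\tau$, with $0<\tau<1$, and denote the new distance by $d'$. Consider the cells for $d'$ with delay $\delta=\varphi(y)$.

The old geodesics from $y'$ to $x$ and from $y$ to $z$ avoid $e$, so their lengths are unchanged. Uniqueness of geodesics gives $d'(y,x)>d(y,x)$ and $d(y',z)>d(y,z)-\xi$. The first inequality shows that $y$ lies in the cell of $z$. The second shows that $\varphi(y')<\delta$, and hence that $y'$ lies in the cell of $x$. So $e$ joins the two cells, and by (4) it has

$$\lambda=d(y,x)+\tau/2\le k+1.$$

Every vertex $u$ in the cell of $x$ satisfies $\varphi(u)<\delta$. Indeed, if the old geodesic from $u$ to $z$ uses $e$, it passes through $y'$, and then $\varphi(u)\le\varphi(y')<\delta$. If it does not use $e$, then

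$$d(u,x)\le d'(u,x)<d'(u,z)+\delta=d(u,z)+\delta.$$

By (ii), the cell of $x$ therefore has at most $v$ corners of label at most $k+1$. Moreover, (i) and the triangle inequality give

$$0\le\delta+d'(x,z)\le2k+1.\tag{23}$$

Fix $e$, its orientation and all the other lengths. Then $\delta-\xi=d(y',x)-d(y,z)$ can be computed in $M\setminus e$, so it does not depend on $\xi$. Hence $(\xi,\tau)\mapsto(\delta,\xi')$ is injective, with Jacobian of absolute value 1. Also $e^{-\xi}\le e\cdot e^{-\xi'}$.

It follows that $W_n(k,v)-2nz_n$ is at most a constant times the integral, over configurations with a marked corner $z$ and over $\delta$, of the number of edges joining the cells with $\lambda\le k+1$. The integral is restricted to the range of $\delta$ just displayed, and to cells of $x$ with at most $v$ corners of label at most $k+1$.

The event $d'(x,z)>N^2$ is negligible, so we may suppose that $|\delta|=O(N^2)$. By Lemma 4.1, the number of edges is then at most $L\sqrt v$, up to a negligible contribution. We obtain the bound $C\,nz_n(2k+1)L\sqrt v$, and (B) concludes. □

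**5. Occurrences of small labels.** Proposition 4.2 bounds the number of forks in a ball by means of the square root of its volume. Proposition 3.3 bounds the volume by means of the number of forks. Together they give an inequality that improves on iteration.

THEOREM 5.1. *Let $\varepsilon>0$. Outside a negligible event, every ball of radius $k\ge1$ for the distance $d$ contains at most $k^4N^{2\eta+\varepsilon}$ corners.*

PROOF. Let $\mathcal P(a)$ be the statement of the theorem, for all $\varepsilon>0$, with $a$ in place of $2\eta$. Clearly $\mathcal P(1)$ holds. We show that $\mathcal P(a)$ implies $\mathcal P(a/2+\eta)$. The theorem then follows, because the iterates of $a\mapsto a/2+\eta$ converge to $2\eta$. It is enough to treat balls centered at the root, with $k\le N$ an integer.

Let $B$ be the operator of the tame trajectories whose first and last labels are at most $k$. Let $R$ be the operator of the tame rising trajectories that start at dual height 0 and whose last label is at most $k$. Cutting a trajectory at the first time its dual height is minimal gives the inequality of kernels

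$$B\le\sum_{j\ge0}R_jR_j^*.$$

The norm of the right-hand side is the squared norm of the map $(f_j)\mapsto\sum_jR_jf_j$. We may therefore split $R$ according to the number of steps and use the triangle inequality. Empty trajectories contribute at most 1.

For $m=1,2,4,\dots$, let $R^{(m)}$ collect the trajectories whose number of steps lies in $[m,2m)$. By (T4), the positive operator $R_j^{(m)}R_j^{(m)*}$ is supported on dual heights between $j$ and $j+L\sqrt{2m}$. Hence

$$\Big\|\sum_jR_j^{(m)}R_j^{(m)*}\Big\|\lesssim\sqrt m\,\|R^{(m)}\|^2.$$

A double for $R^{(m)}$ has size in $[m,2m)$ and satisfies $d(y,z)\le k$. Apply Proposition 4.2 with $x$ and $z$ exchanged. By $\mathcal P(a)$, its condition (ii) holds with $v=(k+1)^4N^{a+\varepsilon}$ outside a negligible event. Proposition 3.3 now gives

$$\|R^{(m)}\|^2\lesssim k\cdot m\cdot m^{\gamma-1}k\sqrt v\lesssim k^4m^\gamma N^{(a+\varepsilon)/2}.$$

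Since $m^{\gamma+1/2}\lesssim N^\eta$, we conclude that for large $N$

$$\|B\|\le b:=k^4N^{a/2+\eta+\varepsilon}.$$

Fix an integer $q$ and put $V=\lceil bN^\varepsilon\rceil$. A tame contour with more than $V$ corners of label at most $k$ can be cut in at least $\binom Vq$ ways into $q+1$ trajectories counted by $B$. By (7), the weight of such contours is at most

$$C\binom Vq^{-1}\langle\Omega,B^{q+1}\Omega\rangle\le C_q\,b\,N^{-q\varepsilon}.$$

As $q$ and $\varepsilon$ are arbitrary, $\mathcal P(a/2+\eta)$ follows. □

**6. Occurrences of large labels.** We show that a very long geodesic must cross many narrow necks, and that under (B) each neck is costly. The argument plays the role that the absence of common points of increase plays for the Brownian snake in [17].

6.1. *Drops of the label.* A tame trajectory is *good* if, on each rising piece of $t$ steps of the trajectory or of its reversal, the label never drops more than $L^4t^{1/4}$ below its initial value.

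LEMMA 6.1. *Outside a negligible event, the contour is good.*

PROOF. Fix $t\ge1$ and put $k=L^4t^{1/4}$. Let $R$ be the operator of the tame rising trajectories of $t$ steps that start at dual height 0 and drop by more than $k$. By (7), the contours containing such a piece, or its reversal, have weight at most $C\sum_{j=O(N)}\langle\Xi,R_j\Xi\rangle$. So it suffices to show that $\|R\|=O(N^{-A})$ for every $A$.

We have $\|R\|^2=\|R^*R\|$ and $R^*R=T[\mathcal E]$. The trajectories in $\mathcal E$ have $2t$ steps, begin and end at dual height 0, and satisfy (T1)–(T3) with $2L$ in place of $L$. They drop by more than $k$ and by at most $2tL$. By Proposition 3.3, it remains to show that the doubles of $\mathcal E$ are negligible.

In such a double, $x$ and $z$ are corners of the same face $F$, and $d(y,x)>k$. Each of the two halves visits a corner at $y$; call these corners $c_1$ and $c_2$. The halves have no dual edge in common, so the path from $c_1$ to $c_2$ in the dual tree passes through $F$. All faces have degree at most $4L$. By (T1), the labels around any face therefore differ by at most $\Delta=4L^2$.

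Move the root to $c_1$ and forget $x$ and $z$, at the cost of a polynomial factor. Write the dual path from $c_1$ to $c_2$ as $F_0,e_1,F_1,\dots,e_m,F_m$. We have $m\ge1$ because $k>\Delta$. By Lemma 3.2 we may assume $m\le2L\sqrt t$.

Read the contour from $c_1$ to $c_2$ in both directions. Each of the two readings pushes $e_1,\dots,e_m$ in this order. Let $\zeta_j$ consist of the two primal stacks at which $e_j$ is pushed, together with the spin and the variable $\lambda$ of $e_j$. Split the weight (6) of each of these pushes between $F_{j-1}$ and $F_j$, giving each face its own factor $K$ and the square root of the other factors.

Between the pushes of $e_j$ and $e_{j+1}$, each reading makes a rising trajectory from $F_j$ back to $F_j$. Integrating over these two trajectories and over the spin of $F_j$ defines an operator $U$ from $\zeta_j$ to $\zeta_{j+1}$. Reversing both trajectories shows that $U$ is symmetric. In the same way, $F_0$ and $F_m$ contribute $f(\zeta_1)$ and $f(\zeta_m)$ for one and the same function $f\ge0$.

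Let $\ell(\zeta)$ be the top label of the first stack. Restrict $U$ to transitions that change $\ell(\zeta)$ by at most $\Delta$, and restrict $f$ to $\ell(\zeta)\le\Delta$. Our configurations obey these restrictions. The quantity $\langle f,U^{m-1}f\rangle$ is a weight of configurations with one marked corner, so it is at most $C\sum_nnz_n<\infty$.

Lemma 3.1 therefore applies, with $h=\ell(\zeta)/\Delta-1$. Some $e_j$ is incident to $F$, and then $\ell(\zeta_j)>k-\Delta$. The weight to be bounded is thus at most

$$C\sum_{j\le m\le2L\sqrt t}\big\|\mathbf 1_{\ell>k-\Delta}U^{j-1}f\big\|\,\|U^{m-j}f\|\le CL^2t\exp\Big(-\frac{(k/\Delta-2)^2}{4L\sqrt t}\Big).$$

The exponent is at most $-cL^3$, so this weight is negligible. □

6.2. *Necks.* Let $\mathcal Q(v,w)$ be the set of good rising trajectories that start at dual height 0, have at least $w$ steps, and have label greater than the initial one at all times later than $v$.

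LEMMA 6.2. *For $v,w\ge1$,*

$$\|T[\mathcal Q(v,0)]\|^2\lesssim v^{1+\gamma},\qquad\|T[\mathcal Q(v,w)]\|^2\lesssim v\,w^\gamma.$$

PROOF. Such a trajectory drops by at most $k=L^4v^{1/4}$. In a double we therefore have $d(y,x)\le k$.

Measure labels from $y$, so that $\varphi(y)=\ell(x)-\ell(z)$. Let $u$ be a corner visited later than time $v$ in one of the two halves. From $u$ to $z$ the label stays above $\ell(x)$. So the geodesics from $y$ to $u$ and to $z$ coincide up to some label $g>\ell(x)$. It follows that

$$\varphi(u)\ge\big(\ell(u)-\ell(x)\big)-\big(\ell(u)+\ell(z)-2g\big)>\varphi(y).$$

A double of size $n$ thus has $O(\min(n,v))$ corners with $\varphi(u)<\varphi(y)$. Propositions 3.3 and 4.2 give

$$\|T[\mathcal Q(v,w)]\|^2\lesssim k^2\sum_{n\ge w}n^{\gamma-1}\sqrt{\min(n,v)}.$$

Both bounds follow, since $k^2\lesssim\sqrt v$ and $-1/2\le\gamma<0$. For the first bound, note that the empty trajectories add at most 1 to the norm. □

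THEOREM 6.3. *Let $\varepsilon>0$. Outside a negligible event, the label at every time $t\ge1$ of the contour is at most $t^{1/4+8\eta}N^\varepsilon$.*

PROOF. By (7), the weight of the event that the label at time $t$ exceeds $k$ is at most $C\|\mathbf 1_{\ell>k}\Psi_t\|\|\Xi\|$. By (8) and Lemma 6.1, it is therefore enough to prove the following, uniformly in $n=O(N)$: the good contours of size $n$ that reach a label greater than

$$k=n^{1/4+8\eta}N^\varepsilon$$

are negligible. Consider such a contour, and a time $t_*$ at which its label exceeds $k$.

STEP 1. *Zones.* Let $F_0,\dots,F_h$ be the faces in the dual stack at time $t_*$. Let $I_j$ be the maximal time interval containing $t_*$ on which the dual height is at least $j$, and let $g_j$ be the least label on $I_j$. Put $\kappa=3L^4n^{1/4}$.

The contour is rising on $I_j$, and by (T1) and (T2) the labels around $F_j$ differ by at most $L^2$. Since the contour is good, every corner of $F_j$ has label at most $g_j+\kappa$. Dual steps preserve the label, so

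$$g_0=0,\qquad g_j\le g_{j+1}\le g_j+\kappa,\qquad g_h>k-\kappa.$$

For a time $u$, let $j(u)$ be the largest $j$ with $u\in I_j$, and say that $u$ lies in *zone* $\lfloor g_{j(u)}/2\kappa\rfloor$. The zone is nondecreasing before $t_*$ and nonincreasing afterward. With $J=\lfloor(k-\kappa)/2\kappa\rfloor$, the zones $0,\dots,J-1$ are nonempty and disjoint from $I_h$. Furthermore:

$(*)$ If $u$ lies in zone $i$, then all labels in zones $i+2$ and higher exceed the labels of all corners of $F_{j(u)}$.

STEP 2. *Choice of necks.* Let $v_i$ be the number of times in zone $i$. Fix an integer $q$ and form $q$ consecutive runs of $\lfloor J/q\rfloor$ zones. We claim that each run contains a zone $i$ such that

$$v_{i+1}\le2v_i\qquad\text{and}\qquad\sum_{i'>i\text{ in the run}}v_{i'}\ge c_qJL^{-2}v_i.$$

A sequence of $L$ integers between 1 and $O(N)$ can neither double at every step nor halve at every step. Divide the run into $L$ parts of equal length, up to rounding. One part then has total at most twice that of the next. Divide this part into blocks of $L$ zones and take the block with the smallest total. It contains two consecutive zones with $v_{i+1}\le2v_i$. The number of blocks is of order $J/(qL^2)$, which gives the second inequality.

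For the zone $i$ chosen in run $m$, let $V_m$ be the power of 2 such that $V_m\le v_i<2V_m$. There are $O(\log^qN)$ possible sequences $(V_m)$, so we may fix one of them.

STEP 3. *Decomposition.* Choose a time $u_m$ in each of the $q$ selected zones. This can be done in at least $\prod_mV_m$ ways. Put $j_m=j(u_m)$ and $j_{q+1}=h$.

Suppose that $u_m<t_*$; the other case is symmetric. The part of the contour in $I_{j_m}$ outside $I_{j_{m+1}}$ splits into four pieces:

1. from the beginning of $I_{j_m}$ to $u_m$;
2. from $u_m$ to the last visit to $F_{j_m}$ before $t_*$;
3. from that visit to the beginning of $I_{j_{m+1}}$;
4. from the end of $I_{j_{m+1}}$ to the end of $I_{j_m}$.

Reverse the second and fourth pieces. All four are then rising and start in $F_{j_m}$. By $(*)$ and Step 2, they belong to $\mathcal Q(6V_m,0)$ once the dual stack below $F_{j_m}$ is deleted. The last two pieces together cover all later zones of the run. So one of them has at least $w_m=c_qJL^{-2}V_m/3$ steps. In particular, $w_m\le2n$.

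We turn this into an operator bound. If $O$ acts on states of dual height 0, let $\widehat O$ act in the same way on top of an arbitrary dual stack, so that $\|\widehat O\|\le\|O\|$. Let $O_{q+1}$ be the operator of the tame trajectories from dual height 0 to dual height 0. Its norm is $N^{O(1)}$ by Proposition 3.3. For $m=q,\dots,1$, put

$$A=T[\mathcal Q(6V_m,0)],\qquad A'=T[\mathcal Q(6V_m,w_m)],$$

$$X=A^*\widehat O_{m+1}A'+A'^*\widehat O_{m+1}A,\qquad O_m=XA^*A+A^*AX.$$

Here $A^*A$ accounts for the first two pieces, and $X$ for the last two together with $I_{j_{m+1}}$. Every contour under consideration is counted in $\langle\Xi,\widehat O_1\Xi\rangle$ at least once for each choice of $(u_m)$. The total weight of these contours is therefore at most $C\|O_1\|\prod_mV_m^{-1}$.

By Lemma 6.2,

$$\frac{4\|A\|^3\|A'\|}{V_m}\lesssim V_m^{1+3\gamma/2}w_m^{\gamma/2}=\Big(\frac{V_m}{w_m}\Big)^{1/4}V_m^{3\eta/2}w_m^{\eta/2}\lesssim J^{-1/4}n^{2\eta}\lesssim N^{-\varepsilon/4}.$$

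The weight is thus at most $N^{C-q\varepsilon/4+o(1)}$, with $C$ independent of $q$. Since $q$ is arbitrary, it is negligible. □

**7. Volume growth in the quadrangulation.** It remains to return to the graph distance.

THEOREM 7.1. *Assume* (A) *and* (B), *and let $\varepsilon,A>0$. With $\mathbb P_n$-probability $1-O(n^{-A})$, all vertices $v$ of $Q$ and all $r\ge1$ satisfy*

$$n^{-\varepsilon}\min\big(n,\;r^{4/(1+32\eta)}\big)\le|B_r(v)|\le n^{2\eta+\varepsilon}r^4,$$

*and the diameter of $Q$ is at most $n^{1/4+8\eta+\varepsilon}$.*

PROOF. Take $N=n$. Since $z_n\ge n^{-3}$ for large $n$, negligible events have probability $O(n^{-A})$ for every $A$. We may thus assume the conclusions of Lemma 3.2 and of Theorems 5.1 and 6.3, for every position of the root and with an arbitrarily small $\varepsilon'$ in place of $\varepsilon$.

A path of two edges of $Q$ through a white vertex can be replaced by fewer than $L$ edges of $M$, each of length at most $L$. A geodesic for $d$ gains length at least 1 in every $L^2$ edges. Hence, between black vertices,

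$$d\le L^2d_Q,\qquad d_Q\le2L^2(d+1).$$

Let $v'$ be a black vertex equal or adjacent to $v$. Each vertex of $B_r(v)$ is an end of an edge of $Q$. That edge is a corner of $M$ within $d$-distance $L^2(r+2)$ of $v'$. The upper bound on the volume therefore follows from Theorem 5.1.

Now root $M$ at $v'$. By Theorem 6.3, for every $t\le2n$ the first $t$ corners of the contour lie within $d$-distance $t^{1/4+8\eta}n^{\varepsilon'}$ of $v'$. They belong to at least $t/L$ distinct vertices. This gives the lower bound on the volume and, for $t=2n$, the bound on the diameter. □

For $\eta=0$ the two bounds match.

COROLLARY 7.2. *Assume* (A) *and $Z_n=\mu^nn^{-5/2+o(1)}$. Then* (2) *holds. In particular, uniformly in $1\le r\le n^{1/4}$, the ball around the root satisfies*

$$\mathbb E_n|B_r|=r^4n^{o(1)}.$$

*The diameter, and the distance between two independent uniform vertices, are $n^{1/4+o(1)}$ in probability.*

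For the other values of $\gamma$, note that $n^{2\eta}r^4=n$ precisely when $r=n^{|\gamma|/2}$.

COROLLARY 7.3. *Assume* (A) *and* (B). *For every $\varepsilon>0$, the distance between two independent uniform vertices exceeds $n^{|\gamma|/2-\varepsilon}$ with probability tending to 1.*

REMARK 7.4. Of (B), we used only the upper bound on $z_n$ and a polynomial lower bound. The local form of the interaction is essential. Maps weighted by their number of spanning trees have $z_n=\Theta(n^{-3})$ [20], so they satisfy both bounds with $\eta=0$. Yet their volume growth exponent is strictly less than 4 [12, 14].

REMARK 7.5. The errors in Corollary 7.2 are small powers of $n$. The corollary therefore identifies the exponent at all scales from $n^\varepsilon$ to $n^{1/4}$. It does not give convergence to the Brownian map, nor an estimate at fixed $r$ in the infinite-volume limit. For $\gamma>-1/2$ we do not expect either bound in Theorem 7.1 to be sharp.
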